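\documentclass{article}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newenvironment{proof}{\noindent\textbf{Proof}\ }{\hspace*{\fill}$\Box$\medskip}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\FP}{\mathcal{FP}}
\newcommand{\Zsv}{\mathcal Z^{\rm sv}}
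\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\zm}{\zeta^{\mm}}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mot}{\operatorname{mot}}

\begin{document}

\title{Renormalization and the cosmic Galois group:\\ the small graphs principle.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Feynman integrals lift to motivic periods, on which a ``cosmic Galois group'' acts. Brown conjectured that the conjugates of the integrals of a graph are regularized Feynman integrals, and that those of weight at most $k$ are generated by the minors with at most $k+1$ edges. We prove this conjecture for all graphs with generic Euclidean kinematics, in a stronger form: the conjugates are convergent integrals, and minimally subtracted integrals of minors with at most $k$ edges suffice. For massless graphs we show further that analytic renormalization creates no new period, and that, to all loop orders, the motivic periods of Hodge weight at most $10$ are spanned by $1$, $\zm(3)$ and $\zm(5)$. This excludes $\zm(2)$ and $\zm(4)$. The main tool is a motivic lift of analytic regularization in which minimal subtraction obeys a Stokes formula.
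\end{abstract}

\section*{Introduction.}

Since the work of Connes and Kreimer \cite{CK}, the subtraction of divergences in perturbative quantum field theory has been understood as a Birkhoff decomposition of characters with values in an algebra $A$ of amplitudes. Cartier proposed that a ``cosmic Galois group'', akin to the motivic ones, should act on the constants produced in this way \cite{Ca}, and Connes and Marcolli gave a first candidate \cite{CM}. Menous and Patras noticed that this group does not see the operations performed inside $A$, and they encoded those operations in a semigroup attached to $A$ \cite{MP}. Two questions lie beyond these Hopf algebraic constructions. Which numbers does $A$ have to contain? Where does a Galois group send them?

Brown made both questions precise \cite{Br}. Extending \cite{BEK}, he attached a motive $\mot_G$ to each graph $G$ with generic kinematics, and defined cosmic Galois groups by their action on the periods of $\mot_G$ over the Feynman domain. He summarized the expected theory in one conjecture \cite[Conjecture 1]{Br}: these periods are regularized parametric integrals of $G$, and those of weight at most $k$ lie in the algebra generated by the regularized periods of the minors of $G$ with at most $k+1$ edges. The second half is the \emph{small graphs principle}. It makes a few small graphs constrain all orders of perturbation theory.

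The conjecture required a regularization of motivic periods, which was not available. Brown proved a weaker statement, in which regularized periods are replaced by the periods of certain affine models. He deduced that each weight is finite-dimensional, and he determined the massless periods of weight at most $2$. Conjugates have since been described for one-loop graphs \cite{Ta1,Mo} and for the sunrise \cite{Ta2}. The absence of $\zeta(2)$ and $\zeta(4)$ among massless periods, observed in extensive computations \cite{PS} and closely related to the ``no-$\pi$'' property of massless correlators \cite{BC}, is to our knowledge unproved at all loop orders.

Here we prove the conjecture and settle the question of $\zeta(2)$ and $\zeta(4)$. Weights are Hodge weights, so that $\zeta(n)$ has weight $2n$. The results are the following.
\begin{enumerate}
\item The Galois conjugates of a convergent Feynman integral are linear combinations of \emph{convergent} scalar integrals of the same graph, with raised propagators and in even dimensions (Theorem \ref{th:coaction}).
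\item The periods of $G$ of weight at most $k$ are polynomials in the minimally subtracted integrals of minors with at most $k$ edges (Theorem \ref{th:small}).
\item All Laurent coefficients of analytically regularized massless one-scale amplitudes lie in the algebra $\cF$ generated by the residues of primitive graphs in even dimensions (Theorem \ref{th:nonew}). So do the counterterms and the renormalized values.
\item $W_{10}\cF=\QQ\oplus\QQ\,\zm(3)\oplus\QQ\,\zm(5)$ (Theorem \ref{th:nopi}).
\end{enumerate}
These are unconditional statements about motivic periods. To conclude that the real number $\pi^2$ is not a Feynman period one would need the period conjecture. We do not decide the conjecture of Panzer and Schnetz \cite{PS} that the periods of $\phi^4$ theory, in the fixed dimension $4$, are Galois stable.

The idea behind the second result is simple. The minimally subtracted integral of a total derivative is a sum of minimally subtracted integrals over the facets of a Newton polytope, and these facets are products of minors. Modulo smaller graphs, renormalized values are therefore periods of the top cohomology of a \emph{smooth affine} variety, and such periods have large weight. For the last result we use in addition the determinantal form of the graph polynomial. The classes of lowest weight come from integrals in two space-time dimensions, and those are single-valued multiple zeta values.

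Several ingredients are borrowed. Analytic renormalization is due to Speer \cite{Sp}, and our finite part is the one of Guo, Paycha and Zhang \cite{GPZ}. Continuation of Mellin transforms by integration by parts comes from \cite{NP} and underlies the finite bases of \cite{MPS}. The description of forms by interior lattice points goes back to \cite{Ba}. Brown and Dupont lifted Laurent coefficients to motivic periods for Lauricella functions and for string amplitudes, and treated the single-valued case \cite{BD1,BD2}. A Stokes formula for another regularization is developed in \cite{DPP}. For a recent link between Feynman periods and single-valued zeta values, see \cite{Po}.

Section \ref{s1} fixes notation. Section \ref{s2} constructs regularized motivic integrals and their rules of calculus, and Section \ref{s3} applies them to Mellin transforms. Brown's conjecture is proved in Section \ref{s4}. The last two sections deal with massless amplitudes.

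\section{Notation and motivic fundamentals}\label{s1}

We fix a subfield $K\subset\RR$. Motives are Nori motives over $K$ with rational coefficients \cite{HMS}, and $\cG$ is their Tannaka group for the Betti realization. For $\gamma\in M_B^\vee$ and $\omega\in M_{dR}$, the \emph{motivic period} $[M,\gamma,\omega]$ can be viewed as the function $g\mapsto\langle\gamma,g\omega\rangle$ on $\cG(\CC)$. Its value at $1$ is the numerical period. These functions span a $K$-algebra $\cP$, and $\cP\otimes_K\CC$ is the coordinate ring of $\cG_\CC$.

The Galois action is by right translation. A subspace of $\cP$ is \emph{stable} if its complexification is. Stable subspaces and their quotients carry a weight filtration $W$, for which equivariant maps are strict. We use the six operations on motivic sheaves, which commute with the realization in mixed Hodge modules \cite{IM,Tu}. We also use that direct images do not lower weights \cite{Sa}.

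Let $u=(u_1,\dots,u_m)$ be units on a smooth variety $U$, and let $\nn$ be the ideal $(\nu_1,\dots,\nu_m)$ of $K[\nu]$. The units define a Kummer extension $0\to\QQ(1)^m\to\cL_1\to\QQ\to0$. Its symmetric powers $\cL_r$ form the projective system of logarithm sheaves \cite{HK}. The sheaf $\cL_r$ is an invertible module over $\Lambda_r=\bigoplus_{|a|\le r}\QQ(|a|)\nu^a$, with de Rham realization
\[
\cO_U[\nu]/\nn^{r+1},\qquad \nabla=d+\sum_i\nu_i\,\frac{du_i}{u_i}.
\]
A choice of branches of the $\log u_i$ trivializes its Betti realization. The construction commutes with pull-backs and with integral linear substitutions of $\nu$.

Suppose that $j:U\to V$ is the complement of a normal crossing divisor $D$ in a smooth variety of dimension $n$. The de Rham realizations of $H^n(V,j_!\cL_r)$ and $H^n(U,\cL_r)$ are computed by $\Omega_V^\bullet(\log D)(-D)$ and $\Omega_V^\bullet(\log D)$, with the differential $\nabla$. We write $\widehat H(V,D)$ and $\widehat H(U)$ for their limits in $r$. They are $K[[\nu]]$-modules.

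\section{From analytic regularization to motivic periods}\label{s2}

Let $\sigma\subset\RR^n$ be an open semi-algebraic set defined over $K$. Let $f,u_1,\dots,u_m\in K(x_1,\dots,x_n)$, with $u_i>0$ on $\sigma$; sets of measure zero are disregarded. We assume that $|f|u^{\nu^0}$ is integrable on $\sigma$ for some $\nu^0\in\RR^m$. Analytic regularization continues $\int_\sigma fu^\nu dx$ from $\nu^0$ and expands it at $\nu=0$. We want to lift this expansion to a fraction $h/b$, where $h\in\cP[[\nu]]$ and $b$ is a product of nonzero rational linear forms.

Such a fraction \emph{has coefficients in} a subspace $\cB\subset\cP$ if $h\in\cB[[\nu]]$. Since $(\cP/\cB)[[\nu]]$ has no torsion, this property does not depend on $b$, and it is unchanged when the fraction is multiplied by a nonzero polynomial.

For a prime divisor $S$ on a variety birational to $\mathbb A^n$, put $\nu_S=\sum_i\ord_S(u_i)\,\nu_i$.

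\begin{definition}
A model is a smooth $K$-variety $V$ with a divisor $D$, whose geometric components are smooth and cross normally, such that:
\begin{itemize}
\item $U=V\setminus D$ is open in $\mathbb A^n$, $f$ is regular on $U$, and the $u_i$ are units on $U$;
\item $\sigma\cap U$ is a union of components of $U(\RR)$, relatively compact in $V(\RR)$;
\item $\ord_S(f\,dx)+1+\nu_S(\nu^0)>0$ for every component $S$ of $D$.
\end{itemize}
\end{definition}

Models exist. Take a smooth compactification of a small enough $U$, with a boundary that has strict normal crossings over $K$. If a boundary component meets the closure of $\sigma$, then $\sigma$ contains a local orthant with a facet on that component, and integrability forces the inequality. Remove the other components. In this way one gets a common model for any finite number of integrands.

On a model, the real logarithms trivialize $\cL_r$ over $\sigma$, and integration is a $\Lambda_r$-linear map $\sigma:H^n(V,j_!\cL_r)_B\to(\Lambda_r)_B$. The formula $I(\xi)(g)=g^{-1}\sigma(g\xi)$ defines a $K[[\nu]]$-linear map
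\begin{equation}\label{eq:I}
I:\widehat H(V,D)\longrightarrow\cP[[\nu]].
\end{equation}
Its coefficient of $\nu^a$ is a period of $H^n(V,j_!\cL_r)(-|a|)$. It is equivariant if $\cG$ acts on $\cP$ as above and on each $\nu_i$ as on $\QQ(1)$.

For integers $k=(k_S)$, let $\cK(k)$ be the complex $\Omega_V^\bullet(\log D)(-\sum k_SS)[\nu]/\nn^{r+1}$. On the quotient $\cK(k)/\cK(k+1_S)$, multiplication by $k_S+\nu_S$ is homotopic to zero through the residue along $S$ (compare \cite[2.10]{EV}). Allow only those $k$ with $k_S=1$ whenever $\nu_S=0$. The inclusions between these complexes then identify every $\varprojlim_r\mathbb H^n(V,\cK(k))$ with $\widehat H(V,D)$, once the nonzero forms $\nu_S$ are inverted. Now $f\,dx$ is a section of $\cK(k^0)$, where $k_S^0$ is the least integer such that $k^0_S+\nu_S(\nu^0)>0$. Applying (\ref{eq:I}) to its class, we obtain a fraction that we denote by
\[
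\int_\sigma^{\mm}f\,u^\nu\,dx .
\]
When there are no exponents, this is the usual motivic period $[H^n(V,D),\sigma,f\,dx]$.

\begin{proposition}\label{rules}
This fraction depends neither on the model nor on $\nu^0$, and it extends by linearity to sums of integrands with different $\nu^0$. Moreover:
\begin{enumerate}
\item[(i)] It is additive in $\sigma$, and multiplicative for products of integrals with a common $\nu^0$.
\item[(ii)] It is invariant under rational changes of variables that are diffeomorphisms between the domains.
\item[(iii)] It commutes with integral linear substitutions of $\nu$ whose image contains $\nu^0$. It is a power series if $\nu^0=0$.
\item[(iv)] Let $\eta$ be an $(n-1)$-form on a model, with poles only on components where $\nu_S\ne0$. The integral of $u^\nu\nabla\eta$ is the sum of the integrals of $u^\nu\eta$ over the facets of $\sigma$ that lie on components where $\nu_S=0$.
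\end{enumerate}
\end{proposition}

\begin{proof}
We treat together (ii) and the independence of the model. Given models $V_1,V_2$ for the two sides, resolve the closure of the graph of the change of variables in $V_1\times V_2$. This gives a model $(V',D')$ with morphisms to both. Let $\pi:V'\to V$ be one of them; we may assume $D'\supset\pi^{-1}D$.

A section of $\cK(k^0)$ on $V$ is locally a logarithmic form times a monomial $y^k$, with $k_S+\nu_S(\nu^0)>0$ for all $S$. Along a component of $\pi^{-1}D$, its order and the linear form are $\sum m_Sk_S$ and $\sum m_S\nu_S$, with $m_S\ge0$ not all zero. Hence $\pi^*$ preserves the complexes $\cK(k^0)$. It also preserves $\cK(1)$, and the intersection of the two. Passing from $D'$ to $\pi^{-1}D$ gives inclusions of these three complexes. So the classes defined on $(V,D)$ and on $(V',D')$ have the same image in the localization of $\widehat H(V',\pi^{-1}D)$. Both maps are motivic and respect the chain $\sigma$, so the two integrals agree.

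Linearity, additivity and the independence of $\nu^0$ are clear on a common model. Multiplicativity is the K\"unneth formula. For (iii), note that $k^0_S\neq1$ only if $\nu_S(\nu^0)\ne0$, so that only such forms have to be inverted. For (iv), the sheaf $\cL_r$ extends across the components where $\nu_S=0$. The class of $\nabla\eta$ is the image of the restrictions of $\eta$ under the connecting morphisms from these components. Those morphisms are motivic, and they are transposed to the boundary of chains.
\end{proof}

\begin{example}[Dirichlet integrals]\label{ex:B}
For a finite set $E$ and $a\in\ZZ^E$, let $B_E(a;\nu)$ be the motivic integral of $\prod t_e^{a_e-1+\nu_e}$ over the simplex $\sum t_e=1$. Put $B_E(\nu)=B_E((1,\dots,1);\nu)$, a power series with constant term $1/(|E|-1)!$. Rule (iv) gives the classical relations
\[
(a_e+\nu_e)B_E(a;\nu)=\Big(\sum_{e'}(a_{e'}+\nu_{e'})\Big)B_E(a+1_e;\nu).
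\]
So $B_E(a;\nu)/B_E(\nu)$ is a rational function, regular and nonzero at $0$ if all $a_e\ge1$. For a partition $E=\coprod_{i\in J}E_i$, rules (i) and (ii) give
\begin{equation}\label{eq:merge}
B_E(a;\nu)=B_J(\bar a;\bar\nu)\prod_iB_{E_i}(a;\nu),
\end{equation}
where a bar denotes summation over each block.
\end{example}

\begin{example}[Logarithms]\label{ex:log}
Let $f$ be integrable. We write $\int^\mm_\sigma f\prod_i\log u_i\,dx$ for the coefficient of $\nu_1\cdots\nu_m$. By (iii) it is multilinear in the logarithms. If all $u_i>1$, it equals the motivic integral of $f\,dx\prod dy_i/y_i$ over $1<y_i<u_i$. Indeed, insert $y^\nu$ in the latter, write each interval as the difference of $(0,u_i)$ and $(0,1)$, and rescale. Since $\int^\mm_{(0,1)}y^{\nu}dy/y=1/\nu$ by (iv), one finds $\int^\mm f\prod(u_i^{\nu_i}-1)/\nu_i$. Now set $\nu=0$.
\end{example}

\section{The Mellin module $\cO$.}\label{s3}

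Let $T$ be a split torus with coordinates $x_1,\dots,x_n$. Let $\Phi$ be a Laurent polynomial with positive coefficients in $K$, whose Newton polytope $\Delta$ has dimension $n$. We put
\[
U=T\setminus\{\Phi=0\},\qquad \cO=K[x^{\pm1},\Phi^{-1}],\qquad \theta_i=x_i\partial_i,\qquad d^\times x=\prod dx_i/x_i,
\]
and we make $\cO$ a $K[\nu]$-module by $\nu_i=-\theta_i$. Then $\cO/\nn\cO=H^n_{dR}(U)$, and $\widehat H(U)$ is the $\nn$-adic completion $\widehat\cO$. For $k\ge1$, the form $x^{a+\nu}\Phi^{-k}d^\times x$ is integrable on $\sigma=\RR_{>0}^n$ exactly when $a+\nu$ is interior to $k\Delta$ \cite{NP}. We can therefore define, for every $f\in\cO$,
\[
I(f)=\int^\mm_\sigma f\,x^\nu\,d^\times x .
\]
Let $\cC\subset\cO$ be spanned by the $x^a/\Phi^k$ with $a$ interior to $k\Delta$.

Choose a smooth projective toric variety $P$ whose fan refines the normal fan of $\Delta$. Let $Y\subset P$ be the closure of $\{\Phi=0\}$, let $V=P\setminus Y$, and let $D$ be the toric boundary of $V$. This is a model in which every $\nu_S$ is nonzero. Hence $\widehat H(V,D)\to\widehat\cO$ is an isomorphism after inverting linear forms, and \emph{$I$ extends to a $K[[\nu]]$-linear equivariant map on $\widehat\cO$}, with a fixed denominator. Each coefficient depends only on the class of the argument modulo a power of $\nn$, so $\cO$ and $\widehat\cO$ produce the same coefficients. If $n\geq1$, then $I$ vanishes on Laurent polynomials, since these are torsion elements.

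\begin{lemma}\label{global}
Every class in $H^n_{dR}(V,D)$ is represented by a form $f\,d^\times x$ with $f\in\cC$.
\end{lemma}

\begin{proof}
The logarithmic cotangent bundle of $P$ is trivial. So each term of $\Omega^\bullet_V(\log D)(-D)$ is a sum of copies of the canonical bundle $K_V$. The divisor $Y$ belongs to the line bundle attached to $\Delta$, which is nef and big. By Kawamata--Viehweg vanishing,
\[
H^i(V,K_V)=\varinjlim_kH^i(P,K_P+kY)=0\qquad(i>0).
\]
The hypercohomology is thus computed by global sections. Finally, $H^0(P,K_P+kY)$ is spanned by the $x^a\Phi^{-k}d^\times x$ with $a$ interior to $k\Delta$.
\end{proof}

Each face $F$ of $\Delta$ gives data $T_F,\Phi_F,U_F,\cO_F,I_F$ of the same kind. Here $T_F$ is the quotient torus whose characters are parallel to $F$, and $\Phi_F$ is the part of $\Phi$ supported on $F$, divided by a monomial. For a vertex, $I_F$ is the identity of $K$. A facet $F$ defines a toric divisor, with a valuation $v_F$ and a linear form $\nu_F$; the latter acts on $\cO$ as $-\theta_F$, where $\theta_F$ is the corresponding Euler field. Along this divisor $f$ has a Laurent expansion in eigenvectors of $\theta_F$. We call $\res_Ff\in\cO_F$ its term of degree $0$.

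\begin{lemma}\label{poles}
Let $f\in\cO$.
\begin{enumerate}
\item[(a)] Some nonzero polynomial $q(\nu)$ satisfies $qf\in\cC$. The poles of $I(f)$ are simple, and they lie on hyperplanes $\nu_F=0$ with $v_F(f)\le0$.
\item[(b)] The polar part along a hyperplane is the sum of $I_F(\res_Ff)/\nu_F$ over the facets $F$, at most two, that are parallel to it.
\item[(c)] $I(f)$ is a sum of fractions whose denominators are products of linearly independent forms.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $\nu_F+d$ kills the term of degree $d$ along $F$, and it lowers no valuation. It is invertible in $K[[\nu]]$ unless $d=0$, and one factor $\nu_F$ serves for two opposite facets. A product of such operators makes all valuations positive, and this characterizes $\cC$.

(b) Residues commute with the $\theta_i$. After applying operators of the same kind, not proportional to $\nu_F$, we may assume that $v_F(f)\geq0$ for the facets parallel to the hyperplane, and that the other valuations are positive. Then $\nu_FI(f)=I(-\theta_Ff)$, with $\theta_Ff\in\cC$. Restrict to $\nu_F=0$ by rule (iii), and apply rule (iv) to the contraction of $f\,d^\times x$ with $\theta_F$.

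(c) Let $\Phi'$ be a polynomial with positive coefficients whose polytope $\Delta'$ has the fan of $P$ as normal fan. Expand $f=f\,\Phi'^{\,l}/\Phi'^{\,l}$ into terms $fx^a/\Phi'^{\,l}$, with $a\in l\Delta'$. Such a term has valuation $\le0$ only along facets of $l\Delta'$ that are within a fixed distance of $a$. For large $l$ these facets have a common vertex, so their linear forms are independent. Apply (a) to $\Phi\Phi'$.
\end{proof}

\section{The cosmic Galois group and renormalization.}\label{s4}

Fix a rational Euclidean structure on the space of exponents, and give each subspace the induced one.

\begin{definition}
Let $\phi$ be a sum of fractions as in Lemma \ref{poles}(c). Its finite part $\fp(\phi)$ is the mean of its homogeneous component of degree $0$ for the standard complex Gaussian measure. We call $\fp I(f)$ the minimally subtracted integral of $f$.
\end{definition}

That component is a finite sum of elements of $\cP$ times integrable rational functions, so the mean makes sense. For a power series, $\fp$ is the constant term. Homogeneous functions of nonzero degree have mean zero, so $\fp$ is multiplicative on functions of orthogonal sets of variables. Gaussian integration by parts and the identity $\partial_{\bar z}(1/z)=\pi\delta$ give, for a linear form $\ell$,
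\[
\fp(\ell\,\phi)=\sum_{H}\frac{(\ell,\ell_H)}{(\ell_H,\ell_H)}\,\fp\big((\ell_H\phi)|_H\big),
\]
where $H=\{\ell_H=0\}$ runs over the poles of $\phi$. By induction on the degree of the numerator, the means are rational numbers, and $\fp$ takes its values in $\cP$. With Lemma \ref{poles}(b) we obtain the Stokes formula for minimal subtraction:
\begin{equation}\label{eq:stokes}
\fp I(\ell f)=\sum_{F\text{ facet}}\frac{(\ell,\nu_F)}{(\nu_F,\nu_F)}\,\fp I_F(\res_Ff).
\end{equation}

\begin{proposition}\label{faces}
Let $\cE_d\subset\cP$ be spanned by the $\fp I_F(f)$, for the faces $F$ of dimension at most $d$ and $f\in\cO_F$. Then $\cE_d$ is stable, and $W_k\cE_n\subset\cE_{k-1}$ for all $k\ge1$.
\end{proposition}

\begin{proof}
The group $\cG$ acts on $\nu$ by scalars, so it fixes the rational functions of degree $0$. Hence $\fp\circ I_F$ is equivariant on $\widehat\cO_F$, and its image is stable. Let $\dim F=d\ge1$. By (\ref{eq:stokes}), the induced map to $\cE_d/\cE_{d-1}$ vanishes on $\nn\cO_F$. It also vanishes on Laurent polynomials. We get an equivariant surjection
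\[
\bigoplus_{\dim F=d}H^d_{dR}(U_F)/H^d_{dR}(T_F)\longrightarrow\cE_d/\cE_{d-1}.
\]
Each summand embeds in the cohomology of degree $d+1$ of the smooth variety $T_F$ with supports in $\{\Phi_F=0\}$. So its weights are at least $d+1$. It follows that $W_k(\cE_d/\cE_{d-1})=0$ for $d\ge k$.
\end{proof}

Let now $G$ be a Feynman graph with edge set $E$ and $N=|E|$ edges. The kinematics are Euclidean and generic, that is, no nontrivial partial sum of external momenta vanishes. We assume that the squared masses and the scalar products lie in $K$. Let $\Psi_G(\alpha)$ and $\Xi_G(\alpha)$ be the Symanzik polynomials, as in \cite[\S1]{Br}. Put $\Phi_G=\Psi_G\Xi_G$, or $\Phi_G=\Psi_G$ if there are no masses and no momenta. We work on the torus of $\PP^{N-1}$. The exponents satisfy $\sum\nu_e=0$ and carry the norm $\sum\nu_e^2$. We need two facts from \cite{Br}.
\begin{itemize}
\item One has $\mot_G=H^{N-1}(P^G\setminus Y,D)$, where $P^G$ is an iterated blow-up of $\PP^{N-1}$ along coordinate subspaces, and $Y$ avoids the closure $\sigma_G$ of the positive orthant. Thus $P^G$ is a variety $P$ as in Section \ref{s3}. The space of periods of $G$ is
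\[
\FP(G)=\{[\mot_G,\sigma_G,\omega]\ ;\ \omega\in(\mot_G)_{dR}\},
\]
which is stable by construction.
\item When the variables of a subgraph $\gamma$ tend to $0$, the initial form of $\Psi_G$ is $\Psi_\gamma\Psi_{G/\gamma}$. That of $\Xi_G$ is either $\Psi_\gamma\Xi_{G/\gamma}$ or $\Xi_\gamma\Psi_{G/\gamma}$ \cite[\S2]{Br}.
\end{itemize}
Call $G$ \emph{indecomposable} if its polytope $\Delta_G$ has dimension $N-1$. Otherwise it has no convergent integral. The rays of the fan of $P^G$ are indicator vectors of subgraphs, so every face of $\Delta_G$ is reached by iterating the second fact. Continuing until no factor splits, we see that every face $F$, including $\Delta_G$, is a product:
\begin{equation}\label{eq:face}
U_F=\prod_iU_{G_i},\qquad\dim F=\sum_i(N_i-1).
\end{equation}
Here the $G_i$ are indecomposable minors, with $N_i$ edges, whose edge sets partition $E$. Their spaces of exponents are orthogonal.

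\begin{theorem}[Coaction principle]\label{th:coaction}
If $G$ is indecomposable, $\FP(G)$ is spanned over $K$ by the convergent integrals
\begin{equation}\label{eq:conv}
\int^\mm\frac{\alpha^a}{\Phi_G^k}\,d^\times\alpha,\qquad a\text{ interior to }k\Delta_G .
\end{equation}
In particular their span is Galois stable. For any $G$, the space $\FP(G)$ is spanned by products of such integrals for indecomposable minors.
\end{theorem}

\begin{proof}
The first assertion is Lemma \ref{global}. In general, the pair $(\mot_G,\sigma_G)$ does not change if $P^G$ is replaced by another smooth toric variety refining the normal fan; this follows by excision on a common refinement. We may take $\prod P_i\times(\PP^1)^c$, where the $P_i$ belong to the factors of $F=\Delta_G$ in (\ref{eq:face}). The chain is then a product, and $H^1(\PP^1,\{0,\infty\})=\QQ(0)$. The K\"unneth formula concludes.
\end{proof}

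With kinematics, (\ref{eq:conv}) is a rational multiple of the scalar integral with propagator powers $a_e$ in dimension $4k$. Without kinematics, subdivide each edge $e$ into $a_e$ edges. The new graph $G'$ is primitive and logarithmically divergent in dimension $2k$, and (\ref{eq:conv}) is a rational multiple of its residue $\int^\mm\Omega/\Psi_{G'}^k$. Thus \emph{the residues of primitive scalar graphs in even dimensions span a Galois stable space}. The algebra $\cF$ that they generate is Brown's algebra $\FP^\mm_{0,0}$.

\begin{theorem}[Small graphs principle]\label{th:small}
Let $k\geq1$. Every element of $W_k\FP(G)$ is a $K$-linear combination of products
\[
\prod_i\fp I_{G_i}(f_i),\qquad\sum_i(N_i-1)\le k-1,
\]
of minimally subtracted integrals of indecomposable minors of $G$. In particular, each of these minors has at most $k$ edges.
\end{theorem}

\begin{proof}
Apply Proposition \ref{faces} to $\Delta_G$, on the torus $T_{\Delta_G}$. By Theorem \ref{th:coaction} we have $\FP(G)\subset\cE_n$, where $n=\dim\Delta_G$. Hence $W_k\FP(G)\subset\cE_{k-1}$. Now use (\ref{eq:face}) and the multiplicativity of $I$ and of $\fp$.
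\end{proof}

\begin{remark}
Brown works with families of realizations over the space of kinematics. To recover that setting, choose a Euclidean point with algebraically independent invariants, so that $K$ is the function field of that space. Identities between motivic periods over $K$ spread out to identities of families over a Zariski open set. By strictness, every period of weight at most $k$ in his sense comes from a class in $W_k(\mot_G)_{dR}$. Theorems \ref{th:coaction} and \ref{th:small} therefore prove \cite[Conjecture 1]{Br}, with minimal subtraction as the regularization.
\end{remark}

\section{Renormalizing massless amplitudes}\label{s5}

From now on $K=\QQ$, and graphs have no masses and no momenta. The indecomposable graphs with at least two edges are the $2$-connected ones, multiple edges being allowed. We use the conductances $c_e=1/\alpha_e$ as coordinates. Up to a monomial, $\Psi_G$ becomes the determinant $\Psi^*_G(c)$ of the reduced weighted Laplacian $L(c)$, and it is absolutely irreducible.

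\begin{definition}
The amplitude of $f\in\cO$ is $\varphi_G(f)=I(f)/B_E(\nu)$. We denote by $\cR(G)$ the span of the coefficients of all amplitudes of $G$.
\end{definition}

Numerically $B_E(\nu)=\prod\Gamma(1+\nu_e)/(N-1)!$, which is the factor produced by the Schwinger trick. So, up to a rational function, $\varphi_G(c^a/\Psi_G^{*k})$ is the position space integral in dimension $2k$, with propagators $(x_e^2)^{-a_e-\nu_e}$, measures $d^{2k}x/\pi^k$, and the two ends of one edge held at unit distance. This normalization matters, since $B_E$ itself involves $\zm(2)$. We put
\[
\beta(\nu_1,\nu_2)=B_{\{1,2\}}(-\nu_1,-\nu_2)/B_{\{1,2\}}(\nu_1,\nu_2).
\]

\begin{lemma}\label{amp}
\begin{enumerate}
\item[(a)] The residues of $\varphi_G(f)$ are rational combinations of products of amplitudes of graphs with fewer edges.
\item[(b)] If $G$ is obtained from $G'$ by merging parallel edges, then
\[
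\varphi_{G'}(c^a/\Psi_{G'}^{*k})(\nu)=q(\nu)\,\varphi_G(c^{\bar a}/\Psi_G^{*k})(\bar\nu).
\]
Here $q$ is a nonzero rational function, regular and nonzero at $0$ if all $a_e\ge1$. For two edges $1,2$ in series, there is a similar formula with the additional factor $\beta(\nu_1,\nu_2)$.
\item[(c)] For $g\in\cG(\CC)$ there is a series $\lambda_g\in1+\nn\CC[[\nu]]$ such that $g\varphi_G(f)=\varphi_G(\lambda_g^{-1}gf)$. In particular $\cR(G)$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the exponents of a face, $B_E$ is a rational multiple of $\prod B_{E_i}$, by (\ref{eq:merge}). Apply Lemma \ref{poles}(b) and (\ref{eq:face}).

(b) The polynomial $\Psi^*$ depends on parallel conductances only through their sum. Separating the sum from the proportions splits a Dirichlet integral off $I$, and (\ref{eq:merge}) splits the same one, up to a rational function, off $B_E$. For edges in series, use the variables $\alpha$ in $I$; this reverses the signs of the exponents.

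(c) The series $B_E$ is a Mellin transform for the polynomial $\sum t_e$. All such transforms are proportional to it, by Example \ref{ex:B}. So $gB_E=\lambda_gB_E$, and $\lambda_g(0)=1$ because $B_E(0)$ is rational.
\end{proof}

The amplitudes of the graph with two parallel edges are rational functions. Those of the triangle are rational multiples of $\beta$.

\begin{theorem}\label{th:nonew}
For every $2$-connected graph, $\cR(G)\subset\cF$. Thus the coefficients of the regularized amplitudes generate exactly $\cF$.
\end{theorem}

\begin{proof}
By Lemma \ref{amp}(b) we may take $G$ simple. If $G=G'\setminus e$, the amplitude of $c^a/\Psi_G^{*k}$ is a rational multiple of the residue at $\nu_e=0$ of that of $c^a/\Psi_{G'}^{*k}$. So we may take $G$ complete. By Lemma \ref{poles}(a), it is enough to treat $f=c^a/\Psi^{*k}\in\cC$. Fix an order $m$. In $\cO$ we have
\[
(a_e+\nu_e)f=k\,c^a\,\theta_e\Psi^*/\Psi^{*\,k+1}.
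\]
The right side is a sum of convergent monomials in which $a_e$ has increased and no exponent has decreased. Since $a_e\geq 1$, we may assume that $k\ge3$ and that all $a_e>m$.

The vectors $1_e-1_{e'}$, for $e,e'$ in a common triangle, span the space of exponents. So it suffices to treat the coefficient of $\mu_1\cdots\mu_m$ in $\varphi_G(f)$ at $\nu=\sum_j\mu_j(1_{e_j}-1_{e'_j})$, where $e_j,e_j'$ lie in a triangle $\tau_j$.

Form $G_1$ by adding, for each $j$, a parallel copy of the three edges of $\tau_j$. Give each new edge the exponent $1$, and lower the old exponents accordingly. This defines a convergent monomial $f_1$. Put the exponents $\pm\mu_j$ on the $j$-th copies of $e_j,e'_j$. By (\ref{eq:merge}), $B_{E(G_1)}$ is then a product of even series in the separate variables $\mu_j$. By Lemma \ref{amp}(b), our coefficient is a rational combination of coefficients of square-free monomials in $I(f_1)$. These are integrals of $f_1$ with at most one factor $\log(c_1/c_2)$ for each new triangle, whose conductances we call $c_1,c_2,c_3$.

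We have $c_1/c_2=u_1/u_2$, where
\[
u_i=\frac{c_i\,(c_1c_2+c_1c_3+c_2c_3)}{c_1c_2c_3}>1 .
\]
By multilinearity and symmetry we may replace the factor by $\log u_1$, and then, by Example \ref{ex:log}, by an integration of $dy/y$ over $1<y<u_1$. Now make the star--triangle substitution
\[
c_1=c'+\frac{b_2b_3}{\Sigma},\quad c_2=\frac{b_1b_3}{\Sigma},\quad c_3=\frac{b_1b_2}{\Sigma},\quad y=\frac{\Sigma}{b_1},\qquad\Sigma=b_1+b_2+b_3 .
\]
It maps $\RR_{>0}^4$ diffeomorphically onto the domain, and
\[
dc_1\,dc_2\,dc_3\,\frac{dy}{y}=\frac{b_1(b_2+b_3)}{\Sigma^3}\,dc'\,db_1\,db_2\,db_3 .
\]
Let $G_2$ be the graph in which each triangle so treated is replaced by an edge $c'$ and a star with edges $b_1,b_2,b_3$. Taking the Schur complement at the centres of the stars gives $\Psi^*_{G_2}=\Psi^*_{G_1}\prod\Sigma$. Since $k\ge3$, the denominators $\Sigma^3$ cancel. What remains is a convergent integral of a polynomial divided by $\Psi_{G_2}^{*k}$, that is, an element of $\FP(G_2)$.
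\end{proof}

The theorem identifies the algebra of amplitudes needed in the analytic renormalization of massless one-scale graphs. Restrict the exponents to a rational line $\nu=\lambda\varepsilon$ not contained in a polar hyperplane. Let $p_-$ be the projection of $\cP((\varepsilon))$ on polar parts.

\begin{corollary}\label{birk}
Let $H$ be a conilpotent bialgebra. Let $\psi:H\to\cP((\varepsilon))$ be a unital linear map whose values are polynomials over $\QQ((\varepsilon))$ in such amplitudes. Then the counterterm $\psi_-$ and the renormalized part $\psi_+$ take their values in $\cF((\varepsilon))$. Their formation commutes with the Galois action on the coefficients.
\end{corollary}

Indeed, by \cite{MP} one has $\psi_\pm=j_\pm\odot\psi$, where the elements $j_\pm$ of the universal semigroup involve only products and the projection $p_-$. These operations preserve $\cF((\varepsilon))$ and commute with $\cG$.

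\section{Single-valued periods, MZVs, small weights}\label{s6}

Let $\cG_\ZZ$ be the Galois group of mixed Tate motives over $\ZZ$, a quotient of $\cG$. It is an extension of $\mathbb G_m$ by a prounipotent group, whose Lie algebra is free on one generator in each degree $3,5,7,\dots$ \cite{DG}. Let $F_\infty\in\cG(\QQ)$ be complex conjugation. Let $\Zsv\subset\cP$ consist of the functions that come from $\cG_\ZZ$ and are invariant under \emph{left} translation by the centralizer of $F_\infty$ in $\cG_\ZZ$. This is a stable algebra; compare \cite{Bsv}. Its weights are nonnegative, and
\begin{equation}\label{eq:sv}
W_{10}\Zsv=\QQ\oplus\QQ\,\zm(3)\oplus\QQ\,\zm(5).
\end{equation}
Indeed, $F_\infty$ is semisimple, so its centralizer contains a Levi subgroup $\mathbb G_m$. Hence $\Zsv$ embeds in the functions on the unipotent radical, whose graded dimensions begin with $1,0,0,1,0,1$. Conversely, $\zm(2k+1)$ is a period of an extension of $\QQ(-2k-1)$ by $\QQ$. Its Betti class spans the fixed line of $F_\infty$, on which the centralizer acts trivially.

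\begin{proposition}\label{twodim}
The two-dimensional amplitudes $\varphi_G(c^a/\Psi_G^*)$ have coefficients in $\Zsv$.
\end{proposition}

\begin{proof}
Let $G$ have $m+2$ vertices. Place two of them at $0,1\in\CC$ and the others at $z\in\CC^m$. Let $z_e$ be the difference of the ends of $e$, and let $Q=\sum c_e|z_e|^2$. We compute the motivic integral of $c^{a+\nu}Q^{-m-1}d^\times c\,d^{2m}z$ in two ways.

Completing squares gives $Q=d_0+\sum_{i=1}^md_i|w_i|^2$, where the $d_i(c)$ are positive rational functions with product $\Psi^*$. On each half-plane $\pm\operatorname{Re}w_i>0$, use the coordinates $d_i|w_i|^2/d_0$ and $\operatorname{Im}w_i/\operatorname{Re}w_i$. The integral becomes $I(c^a/\Psi^*)\,\varpi^m/m!$, where $\varpi=\int_\RR^\mm d\tau/(1+\tau^2)$. This also shows that it converges when $a+\nu$ is interior to the Newton polytope of $\Psi^*$. On the other hand, the substitution $t_e=c_e|z_e|^2$ turns it into $B_E(a;\nu)J(\nu)$, where
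\[
J(\nu)=\int^\mm_{\CC^m}\prod_e|z_e|^{-2(a_e+\nu_e)}\,d^{2m}z .
\]
So we must show that $\varpi^{-m}J$ has coefficients in $\Zsv$. By rule (iii), we may give an independent exponent to every pair of vertices.

Let $\cM=\cM_{0,m+3}$. The Weil restriction of $\overline\cM_{0,m+3}$ from $\QQ(i)$ to $\QQ$ is a model for $J$, and all its forms $\nu_S$ are now nonzero. Over $\QQ(i)$, its open part is $\cM\times\cM$, and the chain is the graph of complex conjugation. Over the fraction field of $\CC[[\nu]]$, the cohomology of $(\cM,\cL)$ agrees with the cohomology with compact supports, so it is concentrated in degree $m$. The cohomology that defines $J$ is therefore spanned by the products $\xi\boxtimes\xi'$, with $\xi,\xi'\in H_c^m(\cM,\cL)$. The motives $H^m_c(\cM,\cL_r)$ are mixed Tate. They are unramified over $\ZZ$ by the $\ell$-adic criterion of \cite[\S1]{DG}, because $\overline\cM_{0,m+3}$ is smooth over $\ZZ$ with a relative normal crossing boundary, and the $z_e$ are units on $\cM$ over $\ZZ$.

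The cup product gives an equivariant pairing $(\xi,\xi')\in\Lambda(-m)$, which is semilinear in $\xi'$ for $\nu\mapsto-\nu$. Complex conjugation sends a branch $l$ of $\log z_e$ to the branch $\bar l$, and $l+\bar l$ is the real logarithm of $|z_e|^2$. Hence, up to a fixed sign,
\[
\sigma(\xi\boxtimes\xi')=(\xi,F_\infty\xi').
\]
Let $h\in\cG(\CC)$ fix $\QQ(i)$, and suppose that its image in $\cG_\ZZ$ commutes with $F_\infty$. The last formula gives $\sigma\circ h=\chi(h)^m\,h\circ\sigma$, where $\chi$ is the character of $\QQ(-1)$. Thus $J(hg)=\chi(h)^mJ(g)$, while $\varpi(hg)=\chi(h)\varpi(g)$. Integrals over real chains are also left invariant under $F_\infty$. These elements $h$, together with $F_\infty$, generate the preimage of the centralizer.
\end{proof}

Let $\cO_1\subset\cO$ be the $\QQ[\nu]$-submodule generated by the functions $c^a/\Psi^*$. The next lemma says that two dimensions account for all classes of small weight.

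\begin{lemma}\label{low}
Let $G$ be simple and $2$-connected, with all degrees at least $3$, and let $n=N-1$. Then $W_{10}H^n_{dR}(U)$ lies in the image of $\cO_1$.
\end{lemma}

\begin{proof}
We work over $\CC$. Let $X=T\setminus U$. The $\mathcal D_T$-module $\cO$ underlies a mixed Hodge module, with $W_n\cO=\cO_T$. The quotient $\cO/\cO_T$ has no submodule with support smaller than the irreducible hypersurface $X$. So its socle is the intersection module of $X$, which is $W_{n+1}\cO/\cO_T$. As $\cO_1$ is a $\mathcal D_T$-submodule strictly containing $\cO_T$, it contains $W_{n+1}\cO$. Put $\cQ=\cO/W_{n+1}\cO$. It suffices to show that the weights of $H^0(T,\cQ)=\cQ/\nn\cQ$ are at least $11$.

These weights are at least $n+2$, which settles the case $N\ge10$. Five graphs remain: $K_4$, the wheel with four spokes, $K_5$ minus an edge, the prism, and $K_{3,3}$.

The map $c\mapsto L(c)$ is transversal to the rank stratum at $c$ if and only if no nonzero element of $\operatorname{Sym}^2\ker L(c)$ is killed by all the edge forms $(x_i-x_j)^2$. At a transversal point of corank at most $2$, the variety $X$ is smooth, or is locally the product of a smooth variety and the cone $xy=z^2$. It is then a rational homology manifold, and $\cQ$ vanishes near that point.

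The first three graphs are the cones over $\Gamma=K_3$, the $4$-cycle, and $K_4$ minus an edge. Reduce the Laplacian at the apex. An obstruction to transversality is a nonzero symmetric matrix $R$, supported on the non-edges of $\Gamma$, with $LR=0$. Each column of $R$ has at most one nonzero entry, and no column of $L$ vanishes on $T$. So there is no such $R$. The corank is at most $2$: for $\Gamma=K_3$ because $L\ne0$, and in the other two cases because a matrix of rank one with a zero entry has a zero row or column. Hence $\cQ=0$. The prism is the planar dual of $K_5$ minus an edge, and $c\mapsto1/c$ identifies the two hypersurfaces.

Let $G=K_{3,3}$. In corank at most $2$, an obstruction is a product of two nonzero kernel vectors $x,y$ with $x_ey_e=0$ on every edge. The currents $c_ex_e$ and $c_ey_e$ would be nonzero flows with disjoint supports. This is impossible, because $K_{3,3}$ has no two edge-disjoint cycles. So $\cQ$ is supported on the locus $Z$ of corank $\kappa\ge3$.

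At a point of $Z$, the kernel places the vertices at points $p_i,q_j$ that affinely span $\CC^\kappa$ and are in equilibrium for the weights $c_{ij}$. Some $q_j$ lies outside the affine span of the $p_i$. Equilibrium at such a vertex forces
\[
\sum_ic_{ij}=0,\qquad\sum_ic_{ij}p_i=0 .
\]
So the $p_i$ are collinear, and likewise the $q_j$. Hence $\kappa=3$ and the two lines are skew. These relations then hold for every column, and for every row. It follows that $c_{ij}=s_it_j$ with $\sum s_i=\sum t_j=0$. Conversely, such weights have corank $3$. Thus $Z\cong(\PP^1\setminus\{0,1,\infty\})^2$.

Since no $c_{ij}$ vanishes, the three points on each line are distinct. The nine edge directions form a $3\times3$ grid, which lies on no conic, so transversality holds along $Z$. Therefore $\cQ$ is a quotient of the local system on $Z$ whose fibre is
\[
H^6(GL_3/O_3)=\QQ(-4),
\]
the top cohomology of the space of invertible symmetric $3\times3$ matrices. This system is constant, since a Schur complement trivializes it on a dense open set. So $H^0(T,\cQ)$ is a quotient of $H^2(Z)(-4)$, which has weight $12$.
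\end{proof}

\begin{theorem}\label{th:nopi}
We have $W_{10}\cF=\QQ\oplus\QQ\,\zm(3)\oplus\QQ\,\zm(5)$.
\end{theorem}

\begin{proof}
We show that $W_{10}\cR(G)\subset\Zsv$, by induction on the number of edges. The case $N=2$ is clear. Let $\cB$ be the algebra generated by $\Zsv$ and by the $\cR(G')$ for graphs with fewer edges. These spaces are stable and have nonnegative weights, and multiplication is strict. So $W_{10}\cB\subset\Zsv$ by induction. Proposition \ref{twodim}, applied to the triangle, shows that $\beta$ has coefficients in $\Zsv$. If $G$ has parallel edges or a vertex of degree $2$, then $\cR(G)\subset\cB$ by Lemma \ref{amp}(b).

Otherwise Lemma \ref{low} applies. By Lemma \ref{amp}(a), amplitudes have no poles modulo $\cB$, and we get a $\QQ[[\nu]]$-linear map
\[
\bar\varphi:\widehat\cO\longrightarrow(\cP/\cB)[[\nu]].
\]
Let $\cB_r$ be spanned by $\cB_{-1}=\cB$ and the coefficients of $\bar\varphi$ of order at most $r$. Modulo $\cB_{r-1}$, each coefficient of order $r$ vanishes on $\nn\widehat\cO$. By Lemma \ref{amp}(c), it defines an equivariant map
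\[
H^n_{dR}(U)(-r)\longrightarrow\cB_r/\cB_{r-1},
\]
and these maps are jointly surjective. By Proposition \ref{twodim} they vanish on the image of $\cO_1$. By Lemma \ref{low}, the weights of $\cB_r/\cB_{r-1}$ are therefore at least $11+2r$. Since $\cR(G)\subset\bigcup_r\cB_r$, we get $W_{10}\cR(G)\subset W_{10}\cB\subset\Zsv$. The spaces $\cR(G)$ generate $\cF$, so $W_{10}\cF\subset\Zsv$.

In view of (\ref{eq:sv}), it remains to see that odd zeta values occur. The iterated integrals defining $\zm(k)$ give
\[
(1+\nu_1+\nu_2)B_{\{1,2\}}(\nu)=1+\nu_2\sum_{k\ge2}\zm(k)(-\nu_1)^{k-1}+O(\nu_2^2)
\]
(see also \cite{BD1}). So, up to a rational factor, $\beta=1-2\nu_2\sum_{k\ge1}\zm(2k+1)\nu_1^{2k}+O(\nu_2^2)$. Its coefficients lie in $\cF$, by Theorem \ref{th:nonew}.
\end{proof}

Since $\cF$ is stable, this computation in small weights constrains the periods of every weight.

\begin{corollary}
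Let $\xi$ be the motivic residue of a primitive graph, of any loop order and in any even dimension. More generally, let $\xi$ be a coefficient of a counterterm or of a renormalized value as in Corollary \ref{birk}. Then every linear combination of conjugates of $\xi$ that has weight at most $10$ is a combination of $1$, $\zm(3)$ and $\zm(5)$. In particular, for $k\geq1$ and $p$ prime, $\xi$ is not a nonzero multiple of
\[
\zm(2),\quad\zm(4),\quad\zm(2)\zm(2k+1),\quad\zm(4)\zm(2k+1)\quad\text{or}\quad\log^\mm(p)\,\zm(2k+1).
\]
\end{corollary}

The argument stops at weight $10$. To decide whether $\zm(6)$ belongs to $\cF$ in the same way, one would have to treat the weight $12$ classes of $K_{3,3}$ and the graphs with $10$ or $11$ edges.

\end{document}
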